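# Agnostically Learning Halfspaces under Arbitrary Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quasi-polynomial time algorithm for agnostically learning halfspaces when the examples come from an unknown mixture of $k$ Gaussians in $\mathbb R^d$. The algorithm uses $\mathrm{poly}(k)\cdot d^{\mathrm{poly}(1/\varepsilon)}$ examples, runs in time $(dk)^{\mathrm{poly}(1/\varepsilon)\cdot\tilde O(\log k)}$, and outputs a classifier with error at most $\mathrm{opt}+\varepsilon$. The labels, weights, means and covariances are all arbitrary. More generally, it learns any Boolean function of $h$ halfspaces, with $\mathrm{poly}(h/\varepsilon)$ in place of $\mathrm{poly}(1/\varepsilon)$. It also comes with a tester that makes its guarantee sound under every distribution.

The standard approach to such problems first estimates the mixture, which has statistical query complexity $d^{\Omega(k)}$. Our result replaces $k$ in the exponent by $\log k\log\log k$. We never recover the components. They appear only in a sum-of-squares proof that a convex relaxation of the concept class cannot fit random labels.

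## 1 Introduction

Must we understand the distribution of our inputs before we can learn to classify them? If a concept class is easy to learn on each of $k$ populations, does it stay easy when their examples are pooled without identifiers?

For halfspaces and one Gaussian population, the problem is well understood. Polynomial regression reaches error $\mathrm{opt}+\varepsilon$ under arbitrary label noise in time $d^{\mathrm{poly}(1/\varepsilon)}$ [KKMS08]. Statistical query (SQ) algorithms need a running time of this form [DKPZ21]. Without a distributional assumption, even weak agnostic learning is hard under standard lattice assumptions [Tie23].

Mixtures lie between these two settings. Blais, O'Donnell and Wimmer [BOW10] learned under mixtures of a constant number of product distributions by first estimating the mixture and then running regression. Blanc, Lange, Malik and Tan [BLMT23] proposed a general program of *lifting* learners from simple distributions to distributions assembled from simple pieces.

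**Learning under Gaussian mixtures.** For Gaussian mixtures, the two-stage approach is limited by its first stage. Mixtures can be estimated in polynomial time for fixed $k$ [MV10, BDJ+22]. However, even improper density estimation has SQ complexity $d^{\Omega(k)}$ for $k$ up to a small power of $d$ [DKS17], and there is cryptographic evidence of hardness as well [BRST21]. Running polynomial regression directly fails already for $k=2$ and $d=1$ (Section 2). To our knowledge, no agnostic learner for general Gaussian mixtures with running time $d^{o(k)}$ was known, even for one halfspace and constant $\varepsilon$.

**This work.** We show that the exponential dependence on $k$ is unnecessary. At constant accuracy, halfspaces and their intersections can be learned in quasi-polynomial time under any mixture of $\mathrm{poly}(d)$ Gaussians.

### 1.1 Our Results

Let $\mathcal H_h$ be the class of functions
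$$x\mapsto F\big(\mathrm{sign}(\langle w_1,x\rangle-\theta_1),\dots,\mathrm{sign}(\langle w_h,x\rangle-\theta_h)\big),$$
where $F:\{\pm1\}^h\to\{\pm1\}$ is arbitrary and $\mathrm{sign}(0)=1$.

**Definition 1.1 (Agnostic learning under a Gaussian mixture).** The learner receives independent examples from a distribution $\mathcal D$ on $\mathbb R^d\times\{\pm1\}$. We call $\mathcal D$ a *$k$-mixture instance* if its marginal on $\mathbb R^d$ is a convex combination of at most $k$ Gaussians, possibly degenerate. We write $\mathrm{err}(f)=\Pr_{\mathcal D}[f(x)\ne y]$ and $\mathrm{opt}=\inf_{f\in\mathcal H_h}\mathrm{err}(f)$.

**Theorem 1.2 (Main result).** *Let $d,k\ge3$, $h\ge1$ and $\varepsilon\in(0,1)$. There is an algorithm that draws $k^{O(1)}d^{\mathrm{poly}(h/\varepsilon)}$ examples from any $k$-mixture instance and runs in time*
$$(dk)^{\mathrm{poly}(h/\varepsilon)\cdot\log k\log\log k}.$$
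*With probability at least $0.98$, it outputs a classifier with error at most $\mathrm{opt}+\varepsilon$. The classifier can be evaluated within the same time bound.*

**Remark 1.3.** We assume no separation, minimum weight, margin or bound on condition numbers. In particular, the theorem covers the "parallel pancakes" mixtures that make density estimation hard. Time is measured in the real-arithmetic model of Section 3.1.

**Running time and sample complexity.** The number of examples is polynomial in $k$. The factor $\mathrm{poly}(1/\varepsilon)$ in the exponent is needed for SQ algorithms even when $k=1$. The learner is improper, and we do not know whether the factor $\tilde O(\log k)$ can be removed.

**Testable learning.** The algorithm can also check that its guarantee holds, in the sense of Rubinfeld and Vasilyan [RV23]. As in [GKSV23], a single tester accepts a whole family of marginals.

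**Theorem 1.4.** *Within the same sample and time bounds, there is an algorithm that either rejects or outputs a classifier, with the following guarantees.*

1. *On every $k$-mixture instance, it rejects with probability at most $0.01$.*
2. *On every distribution $\mathcal D$, it outputs a classifier of error above $\mathrm{opt}+\varepsilon$ with probability at most $0.01$.*

Theorem 1.4 implies Theorem 1.2.

### 1.2 Comparison with Related Work

**Learning under mixtures.** Blanc, Lange, Strassle and Tan [BLST25] showed that lifting does not require learning the marginal. Their pieces must lie on disjoint subcubes of small codimension, which their algorithm enumerates. Gaussian components overlap and have no such short description. Talwar [Tal20] studies noise-tolerant learning under log-concave mixtures with a margin assumption.

**Functions of halfspaces.** Recent agnostic learners such as [DKM26] concern a single log-concave marginal. For arbitrary marginals and noiseless labels, Alman, Patel and Servedio [APS26] obtain time $2^{\sqrt d(\log d)^{O(h)}}$. For arbitrary labels and marginals on the Boolean cube, Esfandiari and Hajiaghayi [EH26] obtain time $2^{O(d/\log\log d)}$.

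**Techniques from earlier work.** The passage from refuting random labels to learning is due to Vadhan [Vad17] and Kothari and Livni [KL18]. We implement it with the random-playout forecaster of [CS11].

Our certificate is a variant of certifiable anti-concentration [KKK19, RY20]. We use two techniques of Ivkov and Kothari [IK22]. One reduces the additive slack of such a certificate by powering and then conditions on tuples of points (see also [BK21]). The other alternates coarse sum-of-squares estimates with renormalization and pruning, which removes the dependence on condition numbers. Their algorithm recovers components of weight $1/k$ and takes time $d^{\mathrm{poly}(k)}$.

Our partitioning also uses randomized filtering and multi-filtering [DKS18, DK23] and region growing [LR99, Sey95].

## 2 Technical Overview

**Why regression fails.** Take the marginal $\frac12\mathcal N(0,1)+\frac12\mathcal N(0,\delta^2)$ and the target $\mathrm{sign}(x)$. A polynomial of fixed degree with bounded error on the first component is nearly constant on the second as $\delta\to0$. In high dimension, each component has its own scale in each direction, and finding these scales is hard.

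**Using the components only in the proof.** To learn, it suffices to certify that no concept correlates with *random* labels on the sample. We write a sum-of-squares (SoS) relaxation whose variables describe only the concept and its values on the sample. The analysis of this relaxation may use the true components, although the algorithm cannot find them. On one component, after rescaling by that component's second moment, a halfspace is close to a polynomial of degree $\mathrm{poly}(1/\varepsilon)$. Such polynomials cannot fit random labels. This degree does not depend on $k$.

### 2.1 The Obstacle: Unknown Scales

Let $V(w)$ be the second moment of a component in direction $w$, and let $c$ be the correlation with the random labels on that component. The argument above proves
$$V(w)^{\nu}(\varepsilon-c)\ge0$$
for some exponent $\nu$. In an SoS proof we cannot cancel the factor $V(w)^\nu$, and $V(w)$ can be arbitrarily small.

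### 2.2 Refuting or Finding a Thin Form: Theorem 4.3

If the relaxation nevertheless fits the labels on some component, we condition on its agreeing with $m$ of those labels. This drives $V(w)$ down exponentially in $m$. The conditional second moment of $w$ is then a quadratic form $Q$ that is tiny on the component but has a large sum over the current set of points.

### 2.3 Splitting and Partitioning: Theorem 6.1

We split the points by thresholding $Q$, renormalize each side, and repeat. Splits must rarely cut through components, because the certificate needs a constant fraction of its component to be present.

On every Gaussian, $\log Q(x)$ has exponential tails of constant width. Hence a range of length $\tilde O(\log(k/\varepsilon)/\varepsilon)$ for $\log Q$ contains a threshold whose cut is cheap compared with the entropy of the split. These entropies sum to $O(\log(k/\varepsilon))$ per point. The length of the range determines $m$, which gives the exponent $\tilde O(\log k)$. A final cell may still contain many distinct components.

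## 3 Preliminaries

We append a coordinate equal to $1$ to every example, so halfspaces become homogeneous in $\mathbb R^{d+1}$. For a matrix $Q$, write $Q(x)=x^\top Qx$. The symbol $\mathbb E_{i\in A}$ denotes the average over a finite set $A$. Tensor norms are Frobenius norms, logarithms are natural, and $H$ is the binary entropy.

We assume $\varepsilon\le1/100$ and prove an excess error of $O(\varepsilon)$, which suffices after rescaling. Fix
$$\alpha=\frac\varepsilon k,\qquad \beta=\frac\alpha4,\qquad \Lambda=\log\frac{2e}{\beta},\qquad \tau=\varepsilon\exp\Big(-\frac{8\Lambda\log(2\Lambda)}{\varepsilon}\Big),$$
$$\eta=\Big(\frac{\varepsilon}{64h}\Big)^2,\qquad \kappa=\frac{\varepsilon}{2^{h+2}}.$$
The sample size is $n=k^{C}d^{(h/\varepsilon)^C}$, rounded up, for a sufficiently large absolute constant $C$.

### 3.1 Computational Model

We count operations on real numbers. Following a common convention for SoS algorithms, we treat semidefinite programs with bounded feasible regions as exactly solvable in polynomial time. We do not analyze bit complexity.

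### 3.2 Sum-of-Squares Preliminaries

A *degree-$t$ pseudo-expectation* for a system of polynomial constraints is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $t$, with $\tilde{\mathbb E}1=1$. Within this degree, it must vanish on multiples of the equality constraints. It must also be nonnegative on any square times any product of inequality constraints. With $n^{O(1)}$ variables and constraints, we can optimize over such functionals in time $n^{O(t)}$.

**Fact 3.1 (Standard certificates).**

1. A nonnegative univariate polynomial is SoS.
2. If a binary form $\Phi$ is nonnegative on $[0,\infty)^2$ and $P_1,P_2$ are SoS, then $\Phi(P_1,P_2)$ is SoS.
3. (Hurwitz's AM–GM certificate.) The form $\frac1b\sum_{l\le b}v_l^{2b}-\prod_{l\le b}v_l^2$ is SoS.
4. The form $\|\Xi\|^2\|v\|^2-\langle\Xi,v\rangle^2$ is SoS. If $\Xi$ is a tensor of order $2q$, then $\|\Xi\|\,\|v\|^{2q}\pm\langle\Xi,v^{\otimes2q}\rangle$ is SoS.

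Item 2 is the homogenized form of the classical representation $\sigma_0(u)+u\sigma_1(u)$, with $\sigma_0,\sigma_1$ SoS, of a polynomial that is nonnegative on $[0,\infty)$.

### 3.3 Analytic Properties of Gaussians

**Fact 3.2 (Carbery–Wright [CW01]).** There is an absolute constant $C_0\ge1$ with the following property. If $x$ is Gaussian and $q\ge0$ is a polynomial of degree at most two with $\mathbb Eq(x)>0$, then $\Pr[q(x)\le u\,\mathbb Eq(x)]\le C_0\sqrt u$ for all $u>0$.

**Lemma 3.3 (Sign approximator).** *There is an odd polynomial $p$ of degree $D=O(h^2/\eta^4)$ with $zp(z)\ge0$ on $\mathbb R$ such that every Gaussian $Z$ with $\mathbb EZ^2=1$, centered or not, satisfies*
$$\mathbb E(1-p(Z)^2)^2\le\eta/2,\qquad \mathbb E\,p(Z)^{2b}\le3/2\quad(0\le b\le2h^2).$$

The proof is in Appendix A. We fix this $p$ throughout.

## 4 Refuting or Finding a Thin Form

This section shows that a pseudo-expectation that fits random labels on a component yields a quadratic form that is tiny on that component.

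Fix a component with second moment matrix $M=\mathbb E\,xx^\top$. Put $V(w)=w^\top Mw$ and, formally, $z_i=\langle w,x_i\rangle/\sqrt{V(w)}$. An even polynomial in $z_i$ is a rational function of $w$. Write $p(z)=\sum_bp_bz^b$ and define
$$\Theta_i=\sum_{b\text{ odd}}p_b\,(M^{\dagger/2}x_i)^{\otimes b}\otimes I^{\otimes(D-b)/2}.$$
For $x_i$ in the range of $M$, we then have $V^{D/2}p(z_i)=\langle\Theta_i,(M^{1/2}w)^{\otimes D}\rangle$.

**Definition 4.1 (Good set).** A set $S\subseteq[n]$ with $|S|\ge\alpha n$ is *good* for $M$ if the following hold.

1. **Second moment:** $\mathbb E_{i\in S}\,x_ix_i^\top\preceq2M$.
2. **Anti-concentration:** for every $Q\succeq0$ with $\langle Q,M\rangle>0$ and every $u>0$, at most a $C_0\sqrt u+\varepsilon\beta$ fraction of $S$ has $Q(x_i)\le u\langle Q,M\rangle$.
3. **Certificates:** the following polynomials in $w$ are SoS:
$$V^{2D}\big(\eta-\mathbb E_{i\in S}(1-p(z_i)^2)^2\big),\qquad V^{bD}\big(2-\mathbb E_{i\in S}\,p(z_i)^{2b}\big)\quad(0\le b\le2h^2).$$
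4. **Bounded features:** $\mathbb E_{i\in S}(1+\|\Theta_i\|)^{2h}\le\sqrt n$.

Signs $\xi_i\in\{\pm1\}$ are *balanced* on $A\subseteq S$ if $\|\mathbb E_{i\in A}\,\xi_i\Theta_i^{\otimes b}\|\le\kappa$ for all $0\le b\le h$.

**Lemma 4.2 (Samples are good).** *Draw $x_1,\dots,x_n$ from a mixture of $k$ Gaussians. Let $S_j$ index the points from component $j$, and let $M_j$ be that component's second moment matrix. With probability at least $1-\varepsilon$, every $S_j$ of size at least $\alpha n$ is good for $M_j$.*

The proof is in Appendix A. Call $Q\succeq0$ a *thin form* for $T\subseteq[n]$ if
$$\sum_{i\in T}Q(x_i)=n\qquad\text{and}\qquad|\{i\in T:Q(x_i)\le\tau\}|\ge\beta n.$$
The main result of this section concerns the constraint system $\mathcal A(T)$ and the polynomials $f_i$ defined in Section 4.1.

**Theorem 4.3 (Refute or find a thin form).** *There is an even $t=\mathrm{poly}(h/\varepsilon)\log k\log\log k$ with the following property. Let $S$ be good, let $A\subseteq S\cap T$ satisfy $|A|\ge|S|/2$, and let $\xi$ be balanced on $A$. Suppose that a degree-$t$ pseudo-expectation for $\mathcal A(T)$ satisfies*
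$$\mathbb E_{i\in A}\,\xi_i\tilde{\mathbb E}f_i\ge2\varepsilon.$$
*Then Algorithm 4.4, which is not given $A$, $S$ or $M$, finds a thin form for $T$ in time $n^{O(t)}$.*

### 4.1 Algorithm

For nonempty $T\subseteq[n]$, the variables are:

- vectors $w_l\in\mathrm{span}\{x_i:i\in T\}$ for $l\in[h]$;
- signs $s_{il}$ for $i\in T$ and $l\in[h]$;
- a truth table $u_\sigma$ for $\sigma\in\{\pm1\}^h$.

The constraints are
$$\mathcal A(T)=\Big\{\ \tfrac1n\sum_{i\in T}\langle w_l,x_i\rangle^2=1,\quad s_{il}^2=1,\quad u_\sigma^2=1,\quad s_{il}\langle w_l,x_i\rangle\ge0\ \Big\}.$$
Let $F(v)=\sum_\sigma u_\sigma\prod_l\frac{1+\sigma_lv_l}2$ and $f_i=F(s_i)$, where $s_i=(s_{i1},\dots,s_{ih})$. Modulo the Boolean equations, $f_i^2=1$, so $|\tilde{\mathbb E}f_i|\le1$. Define
$$R_T(y)=\max_{\tilde{\mathbb E}}\sum_{i\in T}y_i\tilde{\mathbb E}f_i,$$
where the maximum is over degree-$t$ pseudo-expectations for $\mathcal A(T)$. This feasible set is compact, because the normalizing quadratic form is positive definite on the span.

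Every $f\in\mathcal H_h$ gives a solution with $f_i=f(x_i)$. If one of its linear forms vanishes on all of $T$, replace it by the constant coordinate. Then project each weight vector onto the span and rescale. Therefore
$$R_T(y)\ge\sup_{f\in\mathcal H_h}\sum_{i\in T}y_if(x_i).\tag{1}$$
Flipping one label changes $R_T$ by at most $2$.

The integers $N$ and $m$ in the next algorithm are fixed in Sections 4.2 and 4.3.

> **Algorithm 4.4 (Rounding to a thin form).**
>
> **Given:** $T$, signs $\xi\in\{\pm1\}^T$, and a pseudo-expectation for $\mathcal A(T)$.
>
> **Output:** A thin form for $T$, or "none".
>
> **Operation:**
> 1. Enumerate all products $W$ of $m$ factors of the form $(1+\xi_if_i)/2$ and fewer than $N$ factors of the form $\langle w_l,x_i\rangle^2$, with $i\in T$ and $l\in[h]$.
> 2. For each $W$ with $\tilde{\mathbb E}W>0$ and each $l$, compute $Q=\tilde{\mathbb E}[Ww_lw_l^\top]/\tilde{\mathbb E}W$.
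> 3. Return a thin $Q$ if there is one.

The factors $(1+\xi_if_i)/2$ are idempotent, so every $W$ is a square modulo the Boolean equations. Hence every candidate $Q$ is positive semidefinite. The normalization constraint gives $\sum_{i\in T}Q(x_i)=n$.

### 4.2 A Low-Degree Certificate for One Component

Let $V_l=V(w_l)$ and $c=\mathbb E_{i\in A}\,\xi_if_i$. Let $\mathcal K$ be the cone generated under addition and multiplication by squares and the polynomials $s_{il}\langle w_l,x_i\rangle$, modulo the Boolean equations.

**Lemma 4.5 (Scale-weighted refutation).** *Let $S,A,\xi$ be as in Theorem 4.3. For a fixed $\nu=O(h^2D)$ and $N=h\nu$,*
$$(V_1\cdots V_h)^\nu(\varepsilon-c)\in\mathcal K,$$
*with a representation of degree $O(N)$.*

*Proof.* Allow products of the $V_l$ as denominators, and write $P\sqsubseteq P'$ when $P'-P$ lies in the resulting cone. This cone contains $1/V_l=V_l/V_l^2$. We clear denominators at the end. We repeatedly use that $\pm P\sqsubseteq P'$ and $\pm G\sqsubseteq G'$ imply $\pm PG\sqsubseteq P'G'$.

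Put $z_{il}=\langle w_l,x_i\rangle/\sqrt{V_l}$ and $G_{il}=p(z_{il})^2$. The indices $a$ and $i$ range independently over $A$. Since $|A|\ge|S|/2$, Definition 4.1(3) gives
$$\mathbb E_i(1-G_{il})^2\sqsubseteq2\eta,\qquad\mathbb E_iG_{il}^{\,b}\sqsubseteq4\quad(0\le b\le2h^2).\tag{2}$$

*Step 1: Removing the square root.* We pair each point $i$ with an anchor $a$ and define
$$r_l=s_{al}s_{il}\,p(z_{al})\,p(z_{il}).$$
This is a rational function with denominator $V_l^D$. Write $p(z)=zq(z^2)$, where $q\ge0$ on $[0,\infty)$. Fact 3.1(2) shows that $q(z_{il}^2)\sqsupseteq0$. The inequality constraints at $a$ and $i$ then give $r_l\sqsupseteq0$. It follows that
$$(1-r_l^2)^2-(1-r_l)^2=(1-r_l)^2(2r_l+r_l^2)\sqsupseteq0.$$
Also $1-r_l^2=(1-G_{al})+G_{al}(1-G_{il})$. By (2),
$$\mathbb E_{a,i}(1-r_l)^2\sqsubseteq2\,\mathbb E_a(1-G_{al})^2+2\,\mathbb E_aG_{al}^2\cdot\mathbb E_i(1-G_{il})^2\sqsubseteq20\eta.\tag{3}$$

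*Step 2: Replacing signs by polynomials.* Let $\circ$ denote the coordinatewise product. By multilinearity,
$$F(r\circ s_i)=\sum_\sigma F(\sigma\circ s_i)\prod_l\frac{1+\sigma_lr_l}2,$$
and the products on the right sum to $1$. Group each $\sigma\ne(1,\dots,1)$ by its first negative coordinate. This gives $f_i-F(r\circ s_i)=\sum_l(1-r_l)Y_l$, where
$$Y_l=\sum_{\sigma:\ \text{first negative at }l}\frac{F(s_i)-F(\sigma\circ s_i)}2\prod_{l'\ne l}\frac{1+\sigma_{l'}r_{l'}}2.$$
We have $\pm F(\sigma\circ s_i)\sqsubseteq1$, because $F(\sigma\circ s_i)^2=1$. Moreover,
$$\pm\frac{1+r_l}2\sqsubseteq\frac{1+r_l}2,\qquad\pm\frac{1-r_l}2\sqsubseteq\frac{1-r_l}2+\frac{r_l^{2h}}{2h}.$$
The second bound follows from the inequality $r^{2h}\ge2h(r-1)$ on $\mathbb R$ and Fact 3.1(1). Multiplying these bounds and summing over $\sigma$ gives
$$\pm Y_l\sqsubseteq\Gamma:=\prod_{l'}\Big(1+\frac{r_{l'}^{2h}}{2h}\Big),\qquad\text{and hence}\qquad Y_l^2\sqsubseteq\Gamma^2.$$
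By (2), $\mathbb E_{a,i}\,r_l^{2b}=(\mathbb E_iG_{il}^b)^2\sqsubseteq16$ for $b\le2h^2$. Fact 3.1(3) and the binomial theorem now give
$$\mathbb E_{a,i}\Gamma^2\sqsubseteq\frac1h\sum_l\mathbb E_{a,i}\Big(1+\frac{r_l^{2h}}{2h}\Big)^{2h}\sqsubseteq16e\le44.$$
Combining this with (3),
$$\mathbb E_{a,i}\,\xi_i\big(f_i-F(r\circ s_i)\big)\sqsubseteq\sum_l\mathbb E_{a,i}\Big[\frac{\sqrt\eta}2Y_l^2+\frac{(1-r_l)^2}{2\sqrt\eta}\Big]\sqsubseteq32h\sqrt\eta=\frac\varepsilon2.\tag{4}$$

*Step 3: Polynomials do not fit balanced signs.* Expand $F(v)=\sum_{L\subseteq[h]}\hat F_L\prod_{l\in L}v_l$. Each $\hat F_L$ is an average of terms $\pm u_\sigma$, so $\hat F_L^2\sqsubseteq1$. We have
$$\mathbb E_i\,\xi_iF(r\circ s_i)=\sum_L\hat F_L\Big(\prod_{l\in L}s_{al}\Big)Z_{aL},\qquad Z_{aL}=\mathbb E_i\,\xi_i\prod_{l\in L}p(z_{al})p(z_{il}).$$
Put $\Xi=\mathbb E_i\,\xi_i\Theta_i^{\otimes|L|}$. Since $\xi$ is balanced, Fact 3.1(4) gives
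$$Z_{aL}^2=\Big(\prod_{l\in L}G_{al}\Big)\frac{\big\langle\Xi,\bigotimes_{l\in L}(M^{1/2}w_l)^{\otimes D}\big\rangle^2}{\prod_{l\in L}V_l^D}\sqsubseteq\kappa^2\prod_{l\in L}G_{al}.$$
By Fact 3.1(3) and (2), $\mathbb E_aZ_{aL}^2\sqsubseteq4\kappa^2$. Hence
$$\mathbb E_{a,i}\,\xi_iF(r\circ s_i)\sqsubseteq\sum_L\Big(\kappa\hat F_L^2+\frac{\mathbb E_aZ_{aL}^2}{4\kappa}\Big)\sqsubseteq2^{h+1}\kappa=\frac\varepsilon2.\tag{5}$$

Adding (4) and (5) gives $c\sqsubseteq\varepsilon$. Every term of this derivation is homogeneous of degree zero in each $w_l$. It has at most $O(h^2D)$ factors of each $V_l$ in its denominator, and degree $O(h^2)$ in the Boolean variables. Multiplying by $(V_1\cdots V_h)^\nu$, for a large enough even $\nu=O(h^2D)$, clears all denominators, including those inside squares. The resulting degree is $O(N)$. ∎

### 4.3 Analysis of Rounding

Set $c_0=(16C_0)^{-2}$.

**Lemma 4.6 (Typical values).** *Let $S$ be good, let $A\subseteq S$ satisfy $|A|\ge|S|/2$, and let $Q\succeq0$. At least $|S|/4$ indices $i\in A$ satisfy*
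$$c_0\langle Q,M\rangle\le Q(x_i)\le16\langle Q,M\rangle.$$

*Proof.* If $\langle Q,M\rangle=0$, then $Q$ vanishes on $S$ by Definition 4.1(1). Otherwise, Markov's inequality shows that the upper bound fails on at most $|S|/8$ indices. By Definition 4.1(2), the lower bound fails on at most $(1/16+\varepsilon\beta)|S|\le|S|/8$ indices. ∎

*Proof of Theorem 4.3.* Let $m$ be the least even integer with
$$m\ge\frac{2N}\varepsilon\log\frac{32}{c_0\alpha\tau}.$$
Take an even $t=O(hm+N)$ large enough for all the products below. By our choice of $\tau$, we have $t=\mathrm{poly}(h/\varepsilon)\log k\log\log k$.

Put $U_l=\frac1{|S|}\sum_{i\in A}\langle w_l,x_i\rangle^2$. Lemma 4.6 for rank-one $Q$, Definition 4.1(1), and the bound $|S|\ge\alpha n$ give
$$\frac{c_0}4V_l\le U_l\le2V_l,\qquad U_l\le\frac1{\alpha n}\sum_{i\in T}\langle w_l,x_i\rangle^2=\frac1\alpha.\tag{6}$$
These are inequalities between quadratic forms, so they have SoS proofs and may be multiplied together.

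Let $g=(1+c)/2$ and $g_0=(1+\varepsilon)/2$. Since $g$ is an average of idempotents, $g\in\mathcal K$. Multiplying Lemma 4.5 by $\sum_{b<m}g^bg_0^{m-1-b}$ gives
$$(V_1\cdots V_h)^\nu(g_0^m-g^m)\in\mathcal K.$$
Together with (6), this implies
$$\tilde{\mathbb E}\big[g^m(U_1\cdots U_h)^\nu\big]\le\Big(\frac8{c_0\alpha}\Big)^Ng_0^m.$$
On the other hand, the tangent-line inequality for $g\mapsto g^m$ is SoS. Thus $\tilde{\mathbb E}g^m\ge(\tilde{\mathbb E}g)^m\ge((1+2\varepsilon)/2)^m$. Since $(1+\varepsilon)/(1+2\varepsilon)\le e^{-\varepsilon/2}$, our choice of $m$ gives
$$\tilde{\mathbb E}\big[g^m(U_1\cdots U_h)^\nu\big]\le(\tau/4)^N\,\tilde{\mathbb E}g^m.\tag{7}$$

List the $N$ factors of $(U_1\cdots U_h)^\nu$ as $U_{l_1},\dots,U_{l_N}$, and let $\pi_b=\tilde{\mathbb E}[g^mU_{l_1}\cdots U_{l_b}]$. By (7), there is a first $b\ge1$ with $\pi_b\le(\tau/4)\pi_{b-1}$. For this $b$ we have $\pi_{b-1}>0$.

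The polynomial $g^mU_{l_1}\cdots U_{l_{b-1}}$ is a nonnegative combination of the products $W$ enumerated by Algorithm 4.4. So one of them satisfies $\tilde{\mathbb E}W>0$ and $\tilde{\mathbb E}[WU_{l_b}]\le(\tau/4)\tilde{\mathbb E}W$. The corresponding candidate has $\sum_{i\in A}Q(x_i)\le\tau|S|/4$. By Markov's inequality, at least $|A|-|S|/4\ge\beta n$ indices have $Q(x_i)\le\tau$. ∎

## 5 Splitting at a Low-Cost Threshold

This section chooses where to threshold a thin form. Let $Q$ be thin for $T$, and put $\lambda_i=\log Q(x_i)\in[-\infty,\infty)$. Define
$$a(\theta)=\Pr_{i\in T}[\lambda_i\le\theta],\qquad B(\theta)=\mathbb E_{i\in T}\,e^{-|\lambda_i-\theta|/2}.$$
The algorithm can compute $B(\theta)$. Lemma 6.3 will show that it bounds the number of points that the split separates from their hidden component.

**Lemma 5.1 (A cheap threshold).** *Suppose that at least $\beta n$ indices of $T$ have $Q(x_i)>\varepsilon$. Then we can find, in polynomial time, $\theta\in I=[\log\tau,\log\varepsilon]$ with*
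$$B(\theta)\le\frac{4\varepsilon}\Lambda H(a(\theta)).$$
*Both $\{i\in T:\lambda_i\le\theta\}$ and its complement in $T$ have at least $\beta n$ elements.*

*Proof.* The size bounds hold for every $\theta\in I$. Let $\phi$ be the distribution function with density $\frac14e^{-|u|/2}$, and set $\bar a(\theta)=\mathbb E_{i\in T}\,\phi(\theta-\lambda_i)$. Then
$$\bar a'=B/4,\qquad|\bar a-a|\le B/2,\qquad\bar a\in[\beta/2,1-\beta/2]\ \text{ on }I.$$
Consequently,
$$\int_I\frac{\bar a'}{H(\bar a)}\,d\theta\le2\int_{\beta/2}^{1/2}\frac{du}{u\log(1/u)}\le2\log(2\Lambda).$$
Since $|I|=8\Lambda\log(2\Lambda)/\varepsilon$, some $\theta\in I$ has $B\le(\varepsilon/\Lambda)H(\bar a)$.

At this point, let $u=\min(\bar a,1-\bar a)$. Then $H(\bar a)\le u\log(e/u)\le u\Lambda$, so $B\le u$ and $\min(a,1-a)\ge u/2$. By concavity, $H(a)\ge H(\bar a)/2$. Thus $B\le(2\varepsilon/\Lambda)H(a)$.

Finally, round $\theta$ down to the finite set $I\cap\big((\log\tau+\mathbb Z)\cup\{\lambda_i\}_{i\in T}\big)$. This leaves $a$ unchanged and multiplies $B$ by at most $e^{1/2}<2$. So it suffices to search this set. ∎

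## 6 A Relaxation That Cannot Fit Random Labels

We now combine rounding and splitting to partition an unlabeled sample.

**Theorem 6.1.** *On any input $x_1,\dots,x_n$, Algorithm 6.2 runs in time $n^{O(t)}$. It partitions $[n]$ into a set $Z$ and a family $\mathcal P$ of cells. Define*
$$R(y)=|Z|+\sum_{T\in\mathcal P}R_T(y).$$
*If the $x_i$ are drawn from a mixture of $k$ Gaussians, then $\mathbb E\,R(\xi)\le C_1\varepsilon n$ for an absolute constant $C_1$. The expectation is over the sample, the algorithm's randomness, and fresh uniform signs $\xi$.*

> **Algorithm 6.2 (Partitioning the sample).**
>
> **Given:** Unlabeled points $x_1,\dots,x_n$.
>
> **Output:** A discarded set $Z$ and a partition $\mathcal P$ of the remaining indices.
>
> **Operation:** Start with $Z=\emptyset$ and the single cell $[n]$. While some cell $T$ is not final:
> 1. Draw fresh uniform signs $\xi$ on $T$. Compute a pseudo-expectation attaining $R_T(\xi)$, and run Algorithm 4.4.
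> 2. **Finalize.** If no thin form is returned, mark $T$ final.
> 3. **Split.** If a thin form $Q$ is returned and at least $\beta n$ indices of $T$ have $Q(x_i)>\varepsilon$, split $T$ using Lemma 5.1.
> 4. **Filter.** In the remaining case, choose one $i\in T$ with probability $Q(x_i)/n$ and move it to $Z$.

At the times of their creation, the leaves of the splitting tree are disjoint sets of size at least $\beta n$. So there are at most $1/\beta$ final cells and fewer than $1/\beta$ splits. There are at most $n$ filtering steps. Thus the loop runs at most $3n$ times, which proves the time bound.

### 6.1 Most Points Stay with Their Component

Fix a sample satisfying the conclusion of Lemma 4.2. For the analysis only, we give each component with $|S_j|\ge\alpha n$ a *core* $A_j$, initially equal to $S_j$, and call that component *active*. The cores of active components change as follows.

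- A filtered point leaves its core.
- When the cell containing $A_j$ is split, $A_j$ keeps the points that lie on the same side of the threshold $e^\theta$ as the number $\langle Q,M_j\rangle$.
- Once $|A_j|<|S_j|/2$, the component becomes inactive and we stop updating its core.

Thus each active core lies in a single cell. Let $J$ be the number of indices that belong to no active core at termination.

**Lemma 6.3.** *$\mathbb EJ=O(\varepsilon n)$.*

*Proof.* Let $\Delta$ be the total number of points removed from cores. The components with $|S_j|<\alpha n$ contain at most $\varepsilon n$ points. A component that became inactive lost more than half of its points. Hence $J\le\varepsilon n+2\Delta$.

*Splits.* Consider a split of $T$ and an active core $A_j\subseteq T$. If $\langle Q,M_j\rangle=0$, the core loses nothing. Otherwise, put $\mu_j=\log\langle Q,M_j\rangle$. Apply Markov's inequality with Definition 4.1(1) if $\mu_j\le\theta$, and Definition 4.1(2) if $\mu_j>\theta$. In both cases, the core loses at most
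$$|S_j|\big(2C_0e^{-|\mu_j-\theta|/2}+\varepsilon\beta\big)$$
points. By Lemma 4.6, at least $|S_j|/4$ indices of $A_j$ have $|\lambda_i-\mu_j|\le\log(1/c_0)$. Therefore
$$|S_j|\,e^{-|\mu_j-\theta|/2}\le4c_0^{-1/2}\sum_{i\in A_j}e^{-|\lambda_i-\theta|/2}.$$
Summing over the disjoint cores and applying Lemma 5.1, the split contributes at most
$$O\big(|T|B(\theta)\big)+\varepsilon\beta n\le O(\varepsilon/\Lambda)\,|T|\,H(a(\theta))+\varepsilon\beta n$$
to $\Delta$.

Consider the potential $\sum_T|T|\max\{0,\log(|T|/(\beta n))\}$, summed over the current cells. It starts below $\Lambda n$ and stays nonnegative. Filtering does not increase it. A split decreases it by exactly $|T|H(a(\theta))$, because both parts have size at least $\beta n$. There are fewer than $1/\beta$ splits, so together they contribute $O(\varepsilon n)$.

*Filtering.* In a filtering step, fewer than $\beta n$ indices of $T$ have $Q(x_i)>\varepsilon$. By Lemma 4.6, each active core in $T$ has at least $|S_j|/4\ge\beta n$ indices with $Q(x_i)\ge c_0\langle Q,M_j\rangle$. Hence $\langle Q,M_j\rangle\le\varepsilon/c_0$. The chosen point therefore lies in an active core with probability at most
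$$\frac1n\sum_{j\text{ active in }T}2|S_j|\langle Q,M_j\rangle\le\frac{2\varepsilon}{c_0}.$$
There are at most $n$ such steps, so they contribute $O(\varepsilon n)$ in expectation. ∎

### 6.2 Putting Things Together

*Proof of Theorem 6.1.* In each iteration, the cell and the cores are determined before $\xi$ is drawn. We use two consequences of the bounded differences inequality.

First, let $A_j\subseteq T$ be an active core and let $0\le b\le h$. By Definition 4.1(4),
$$v:=|A_j|^{-2}\sum_{i\in A_j}\|\Theta_i\|^{2b}\le\frac4{\alpha\sqrt n}.$$
The norm $\|\mathbb E_{i\in A_j}\xi_i\Theta_i^{\otimes b}\|$ has mean at most $\sqrt v\le\kappa/2$. So it exceeds $\kappa$ with probability at most $\exp(-\kappa^2\alpha\sqrt n/32)$.

Second, $\mathbb E_{\xi'}R_T(\xi')\le R_T(\xi)+\varepsilon\beta n$, except with probability $\exp(-\varepsilon^2\beta^2n/2)$.

Take a union bound over the iterations, the components and $b$. With probability at least $1-\varepsilon$, in every iteration the signs are balanced on all active cores in $T$ and the second inequality holds.

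Assume this event. Let $\xi_T$ be the signs drawn when $T$ was marked final. No thin form was found, so Theorem 4.3 shows that the optimal pseudo-expectation has correlation below $2\varepsilon$ on every active core in $T$. Every other index contributes at most $1$. Summing over the at most $1/\beta$ final cells gives
$$\mathbb E_{\xi'}R(\xi')\le|Z|+\sum_{T\in\mathcal P}R_T(\xi_T)+\varepsilon n\le3\varepsilon n+J.$$
Now apply Lemma 6.3. The exceptional events, including that of Lemma 4.2, add at most $2\varepsilon n$, since $R\le n$ always. ∎

## 7 From Refutation to Learning

This section turns $R$ into a classifier. Here $\mathcal D$ is an arbitrary distribution. Let $\rho=\mathbb E\,R(\xi)/n$, where the $x_i$ are drawn from its marginal and $\xi$ is uniform.

> **Algorithm 7.1 (Drawing a classifier).**
>
> **Given:** Examples $(x_i,y_i)_{i\le n}$ from $\mathcal D$.
>
> **Output:** A classifier $\hat f$.
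>
> **Operation:** Draw and store uniform $i\in[n]$, $\xi\in\{\pm1\}^n$ and $\zeta\in[-1,1]$, together with randomness for Algorithm 6.2. On input $x$, the classifier does the following.
> 1. Replace $x_i$ by $x$ and run Algorithm 6.2 to obtain $R$.
> 2. Compute $\gamma=\frac12\big[R(y_{<i},+1,\xi_{>i})-R(y_{<i},-1,\xi_{>i})\big]$.
> 3. Output $\mathrm{sign}(\gamma-\zeta)$.

**Lemma 7.2.** *For every $\mathcal D$, we have $\mathbb E\,\mathrm{err}(\hat f)\le\mathrm{opt}+\rho/2$.*

*Proof.* Flipping one label changes $R$ by at most $2$. So $|\gamma|\le1$, and the output has mean $\gamma$ over $\zeta$. A fresh test example may be identified with $(x_i,y_i)$, since the stored example at position $i$ is never used. The partition depends on neither $i$ nor the labels, and
$$y_i\gamma=R(y_{\le i},\xi_{>i})-\mathbb E_{\xi_i}R(y_{<i},\xi_{\ge i}).$$
After taking expectations, the average over $i$ telescopes. By (1),
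$$\mathbb E[y\hat f(x)]=\frac{\mathbb E\,R(y)-\mathbb E\,R(\xi)}n\ge1-2\,\mathrm{opt}-\rho.$$
The lemma follows from $\mathrm{err}(\hat f)=\frac12(1-\mathbb E_{\mathcal D}[y\hat f(x)])$. ∎

### 7.1 Proof of the Main Theorem

*Proof of Theorems 1.2 and 1.4.* Since $|R|\le n$, we can estimate $\rho$ to within $\varepsilon$, with probability at least $0.999$, from $O(\varepsilon^{-2})$ independent unlabeled samples of size $n$. Reject if the estimate exceeds $(C_1+1)\varepsilon$. By Theorem 6.1, a $k$-mixture instance is rejected with probability at most $0.001$.

If we do not reject, run Algorithm 7.1 independently $O(1/\varepsilon)$ times. By Lemma 7.2 and Markov's inequality, each run has error at most $\mathrm{opt}+\rho/2+\varepsilon$ with probability at least $\varepsilon/2$. So at least one run does with probability $0.999$. Return the classifier with the smallest error on $O(\varepsilon^{-2}\log(1/\varepsilon))$ fresh examples. With probability $0.999$, all of these error estimates are within $\varepsilon$.

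For any $\mathcal D$, outside the three failure events, acceptance implies $\rho\le(C_1+2)\varepsilon$. The output then has error $\mathrm{opt}+O(\varepsilon)$. We used $n\cdot\mathrm{poly}(1/\varepsilon)$ examples and time
$$n^{O(t)}=(dk)^{\mathrm{poly}(h/\varepsilon)\log k\log\log k}.$$
Rescaling $\varepsilon$ completes the proof. ∎

## Appendix A: Deferred Proofs

*Proof of Lemma 3.3.* Let $r$ be odd, let $T_r$ be the Chebyshev polynomial of degree $r$, and put $K(u)=(T_r(u)/u)^2$. Set $D=2r-1$ and $L=16h\sqrt D$, and define
$$p(z)=\int_0^{z/L}K(u)\,du\Big/\int_0^1K(u)\,du.$$
This polynomial is odd and increasing, and $|p|\le1$ on $[-L,L]$.

For $0\le u\le1/r$, we have $|T_r(u)|=\sin(r\arcsin u)\ge2ru/\pi$. So the denominator is at least $4r/\pi^2$. Also $\int_u^1K\le1/u$. Hence, for $0<|z|\le L$,
$$0\le1-p(z)^2\le\frac{6L}{r|z|}\le\frac{192h}{\sqrt D\,|z|}.$$
Put $\omega=(h/\sqrt D)^{1/2}$. By Fact 3.2, $\Pr[|Z|\le\omega]\le C_0\omega$. The region $|Z|\le L$ therefore contributes at most $(C_0+192)\omega$ to $\mathbb E(1-p(Z)^2)^2$. It contributes at most $1$ to each $\mathbb E\,p(Z)^{2b}$.

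For $|z|>L$, Chebyshev's growth bound gives $|p(z)|\le(2|z|/L)^D$. With $q=4h^2D$, both integrands are at most $(2|z|/L)^q$ in this region. Since $\|Z\|_q\le2\sqrt q=L/4$, the region contributes at most $2^{-q}$. Taking $D$ to be a sufficiently large multiple of $h^2/\eta^4$ proves both bounds. ∎

*Proof of Lemma 4.2.* Condition on the assignment of indices to components, and fix $S=S_j$ with $|S|\ge\alpha n$. Its points are independent draws from a Gaussian with mean $\mu$, covariance $\Sigma$ and second moment $M=\Sigma+\mu\mu^\top$. We show that each property fails with probability at most $\varepsilon/(4k)$.

Each coordinate of $\tilde x=M^{\dagger/2}x$ is Gaussian with second moment at most $1$. Thus $\mathbb E\|\tilde x\|^q\le(4q(d+1))^{q/2}$ for $q\ge2$. Since $|p|\le1$ on $[-1,1]$, the absolute values of the coefficients of $p$ sum to $2^{O(D)}$. So every moment used below is at most $d^{\mathrm{poly}(h/\varepsilon)}$, independently of the constant $C$ in the definition of $n$.

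Property 1 follows from Chebyshev's inequality for $\mathbb E_{i\in S}\,\tilde x_i\tilde x_i^\top$ in Frobenius norm. Property 4 follows from Markov's inequality.

For Property 2, sublevel sets of quadratic forms have VC dimension $O(d^2)$. The expected largest difference between their empirical and true probabilities is therefore $O(d/\sqrt{|S|})$. With the required probability this difference is at most $\varepsilon\beta$, and Fact 3.2 applies.

For Property 3, let $(\psi,c_\psi)$ be either $((1-p^2)^2,\eta/2)$ or $(p^{2b},3/2)$, and let $2q=\deg\psi$. For a standard Gaussian $g$, define
$$\Phi(P_1,P_2)=(P_1+P_2)^q\left(c_\psi-\mathbb E\,\psi\Big(\frac{\sqrt{P_1}+\sqrt{P_2}\,g}{\sqrt{P_1+P_2}}\Big)\right).$$
Since $\psi$ is even and the odd moments of $g$ vanish, $\Phi$ is a binary form. By Lemma 3.3, it is nonnegative on $[0,\infty)^2$. Substitute $P_1=\langle w,\mu\rangle^2$ and $P_2=w^\top\Sigma w$. Fact 3.1(2) shows that
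$$V^q\big(c_\psi-\mathbb E_x\,\psi(\langle w,x\rangle/\sqrt V)\big)$$
is SoS.

To pass to the sample, write $\psi(z)=\sum_a\psi_{2a}z^{2a}$. Then
$$V^q\,\psi\big(\langle w,x\rangle/\sqrt V\big)=\big\langle\Psi(x),(M^{1/2}w)^{\otimes2q}\big\rangle,\qquad\Psi(x)=\sum_a\psi_{2a}\,\tilde x^{\otimes2a}\otimes I^{\otimes(q-a)}.$$
By Chebyshev's inequality, $\|\mathbb E_{i\in S}\Psi(x_i)-\mathbb E\,\Psi(x)\|\le\eta/2$ for all $O(h^2)$ choices of $\psi$, with the required probability. By Fact 3.1(4), the polynomial $V^q\big(c_\psi+\eta/2-\mathbb E_{i\in S}\,\psi(z_i)\big)$ is then SoS. This gives both certificates. ∎
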